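# Matching with Delays Has Competitive Ratio Θ(log n / log log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the competitive ratio of online min-cost perfect matching with delays on $n$-point metrics. It is $\Theta(\log n/\log\log n)$ for both deterministic and randomized algorithms, for linear delay and for every unbounded concave delay function. The upper bound is the first below $\log n$, and it matches the 2017 lower bound of Ashlagi et al. The algorithm is deterministic and needs no advance knowledge of the metric. It also handles request-dependent noncrossing delay functions that are revealed only as time passes. A simpler variant is constant-competitive on every ultrametric.

## 1. Introduction

In *min-cost perfect matching with delays* (MPMD), introduced by Emek, Kutten and Wattenhofer [10], an even number $m$ of requests arrive online. Request $r$ arrives at time $a_r$ at a point of a metric space. We write $d(r,s)$ for the distance between the locations of $r$ and $s$. At any time $t$, the algorithm may irrevocably match two pending requests $r,s$ at cost
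$$d(r,s)+f_r(t)+f_s(t),$$
where $f_r$ is the delay function of $r$. Every request must eventually be matched. An algorithm is $c$-competitive if its expected cost is always at most $c\cdot\mathrm{OPT}$, where $\mathrm{OPT}$ is the offline optimum.

Write $r\prec s$ if $r$ comes before $s$ in the arrival order, with ties broken in a fixed way. We set $f_r(t)=0$ for $t\le a_r$. There are three delay models, each containing the previous one.

* **Linear** [10]: $f_r(t)=t-a_r$ for $t\ge a_r$.
* **Concave** (Azar, Ren and Vainstein [6]): $f_r(t)=D(t-a_r)$ for $t\ge a_r$, where $D$ is continuous, increasing, concave and unbounded, with $D(0)=0$.
* **Noncrossing** (Azar, Gan, Lewkowicz, Sun and Umboh [4]): each request has its own function, which we take to be nondecreasing, unbounded and locally absolutely continuous. For $r\prec s$,
$$f_r-f_s\ \text{ is nonnegative and nonincreasing on }[a_s,\infty).\tag{NC}$$

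An algorithm is *non-clairvoyant* if at time $t$ it knows the functions of the arrived requests, matched or not, only up to time $t$.

### Previous results

Let $n$ be the number of points of the metric and $\Delta$ its aspect ratio.

| Setting | Best previous bound | Source |
|---|---|---|
| Linear, randomized | $O(\log n)$ | Azar, Chiplunkar, Kaplan [3] |
| Concave, randomized | $O(\log n)$ | Azar, Ren, Vainstein [6] |
| Linear, deterministic | $O(\log m)$ | Ahmadian et al. [1]; Kuo [12] |
| Concave, deterministic | $O(\log m)$ | Ahmadian et al. [1] |
| Noncrossing, randomized | $O(\log n\log\Delta+\log^2\Delta)$ | Azar et al. [4] |
| Linear, randomized lower bound | $\Omega(\log n/\log\log n)$, with $m=O(n)$ | Ashlagi et al. [2] |

The deterministic $O(\log m)$ bounds improved on $O(m)$ [7, 8], $O(m^{0.59})$ [5] and $O(\log^5m)$ [9]. All of these grow with the length of the input, even on a fixed metric. Azar and Jacob-Fanani [5] asked for a deterministic ratio sublinear in $n$, and to our knowledge none was known. The gap between $\log n$ and $\log n/\log\log n$ has been open since [2, 3].

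### New results

**Theorem 1.** *There is a deterministic non-clairvoyant algorithm for MPMD with noncrossing delays whose competitive ratio is*
$$O\!\left(\frac{\log N}{\log\log N}\right),\qquad N=\min\{n,\Delta\}.$$
*Here $n$ and $\Delta$ may be taken to be the size and aspect ratio of the set of locations actually requested, so $N\le m$. The algorithm knows neither the metric nor any of these parameters in advance.*

For $N<16$ the bound is to be read as $O(1)$. Theorem 1 improves every upper bound in the table.

**Theorem 2.** *On every ultrametric there is a deterministic non-clairvoyant $72$-competitive algorithm for noncrossing delays. The same algorithm is $O(1)$-competitive on the leaves of any 2-hierarchically separated tree (2-HST).*

The guarantees for HSTs in [3, 4, 6] grow with the height of the tree.

For linear delay, Theorem 1 matches the lower bound of [2]. In Section 6 we give a short variant of that lower bound which holds for every concave $D$. Together these give the following.

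**Corollary 3.** *Fix any concave delay function $D$, for example $D(t)=t$. The optimal competitive ratio of MPMD over $n$-point metrics is $\Theta(\log n/\log\log n)$, for both deterministic and randomized algorithms. The same holds with $m$ or $\Delta$ in place of $n$.*

Our results concern the non-bipartite problem only.

### Approach

Suppose requests are routed along a forest of length $O(\mathrm{OPT})$ and matched in batches whose scales are the powers of a number $\rho$. Then each edge need be paid for only $O(1+\log N/\log\rho)$ times, but waiting for a batch multiplies the delay by $\rho$. To profit from a large $\rho$, we need a pairing whose delay before batching is far below $\log N\cdot\mathrm{OPT}$. We construct one with delay $O(\mathrm{OPT})$. This bound holds even when each pair is charged the delay of the *oldest request anywhere on its path*.

The algorithm has three stages, which run concurrently.

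1. Build a forest of length $O(\mathrm{OPT})$ and *release* requests into it.
2. *Commit* released requests in tentative pairs, at total charge $O(\mathrm{OPT})$.
3. Collect committed pairs into batches and match each batch optimally.

Only Stage 3 makes real matches, and it does not influence the other two.

Stage 1 is a form of Goemans–Williamson moat growing [11]. Bienkowski et al. [7] applied moat growing to MPMD, and the idea of slowing it down is due to Ahmadian et al. [1]. The aim of building a cheap forest online comes from Dufay and Wattenhofer [9]. The new ingredients are the growth rule and its analysis through windows, and Stages 2 and 3.

## 2. Preliminaries

For $r\preceq s$, define $\tau(r,s)=\tau(s,r)=f_r(a_s)$. By (NC),
$$0\le f_r(t)-f_s(t)\le\tau(r,s)\qquad\text{for all }t.\tag{1}$$
Thus $\tau(r,s)=\sup_t|f_r(t)-f_s(t)|$. In particular, $\tau$ satisfies the triangle inequality, and $\tau(r,s)\le\tau(r',s')$ whenever $r'\preceq r\preceq s\preceq s'$.

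Let $\delta=d+\tau$. An *edge* is a pair of requests. For a set $E$ of edges, $\delta(E)$ and $\tau(E)$ denote sums over $E$. Offline, it is best to match each pair when its later request arrives. Hence $\mathrm{OPT}=\delta(M^*)$, where $M^*$ is a perfect matching of minimum $\delta$-length.

**Windows.** For a time $t$ and a threshold $\theta>0$, the *window* is
$$X=X(t,\theta)=\{r: f_r'(t)>\theta\}.$$
We ignore the null set of times at which a derivative fails to exist or one of the algorithm's finitely many events occurs. A window contains only arrived requests. We write $\iint$ for integration with respect to $d\theta\,dt$. For any $t_1\le t_2$,
$$\iint \mathbf 1[t_1\le t<t_2,\ r\in X]=f_r(t_2)-f_r(t_1).\tag{2}$$

Let $\partial(E)$ be the number of edges of $E$ with exactly one endpoint in $X$. Then
$$\iint\partial(E)\le 2\tau(E)\le2\delta(E).\tag{3}$$
Indeed, an edge $rs$ with $r\prec s$ contributes $\int|f_r'-f_s'|\,dt$, the total variation of $f_r-f_s$. That function rises from $0$ to $\tau(r,s)$ and is afterwards nonincreasing and nonnegative.

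At any one instant, we process arrivals first and then Stages 1, 2 and 3, each until no further action is possible. Other ties are broken by any fixed rule.

## 3. Stage 1: a short forest

Set $\alpha=1/12$. We maintain a forest $F$ on the arrived requests and call its components *clusters*. We also maintain a subforest $H\subseteq F$ and a radius $y_r$ for each request. An arrived request is either *free* or *released*.

* **Arrival.** A new request $r$ is free, forms its own cluster, and has $y_r=0$.
* **Growth.** If a cluster contains a free request $g$, then each request $r$ in the cluster increases its radius at rate
$$y_r'(t)=\alpha\min\{f_r'(t),f_g'(t)\}.$$
Radii in other clusters stay fixed.
* **Merge.** When $r,s$ lie in different clusters and $y_r+y_s=\delta(r,s)$, add $rs$ to $F$. If both clusters contained a free request, release those two requests and add the $F$-path between them to $H$.

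By induction, each cluster has at most one free request. Its other requests were released in pairs, and each such pair is joined by an $H$-path inside the cluster.

By (NC), the minimum in the growth rule is attained by the earlier of $r$ and $g$. So the rule uses only observed increments of delay.

We always have $y_r(t)\le\alpha f_r(t)$. When $s$ arrives, this gives $y_r+y_s\le\alpha f_r(a_s)\le\delta(r,s)$. Hence $y_r+y_s\le\delta(r,s)$ for as long as $r$ and $s$ are in different clusters. Also, if an edge $rs$ with $r\prec s$ is in $F$ at time $t$, then
$$\delta(r,s)\le \alpha f_r(t)+\alpha f_s(t)\le f_r(t)/6.\tag{4}$$

Every request is eventually released. Otherwise, since $m$ is even, two requests would stay free forever in different clusters. Their radii would tend to infinity, which is impossible.

From now on, $H$ denotes the final forest and $H_t$ the part built by time $t$. Let $W_1$ be the sum, over all requests $r$, of $f_r$ at the release time of $r$.

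**Lemma 4.** *$W_1\le24\,\mathrm{OPT}$ and $\delta(H)\le5\,\mathrm{OPT}$.*

*Proof.* Fix $(t,\theta)$. Call a cluster at time $t$ *active* if it has a free request that lies in $X$. Let $A$ be the number of active clusters. By (2), $\iint A=W_1$.

For any edge $e$, let $\ell_e\in\{0,1,2\}$ count the endpoints of $e$ that lie in $X$ and belong to an active cluster not containing the other endpoint. The growth rule says that $y_r'(t)$ is $\alpha$ times the measure of the set of $\theta$ for which $r\in X$ and the cluster of $r$ is active. So for $e=rs$, the quantity $\alpha\iint\ell_e$ equals $y_r+y_s$ at the moment $r$ and $s$ first share a cluster, or its final value if they never do. Therefore
$$\alpha\iint\ell_e\le\delta(e)\ \text{ for every }e,\qquad\text{with equality for }e\in F.\tag{5}$$

We prove two inequalities for each window.

**First inequality:**
$$A\le\sum_{e\in M^*}\ell_e+\partial(M^*)+\partial(H).\tag{6}$$
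Let $S$ be an active cluster.

Suppose $|S\cap X|$ is odd. Then some $e\in M^*$ has exactly one endpoint in $S\cap X$. If the other endpoint is outside $S$, the first endpoint is counted by $\ell_e$. Otherwise the other endpoint is in $S\setminus X$, and $e$ is counted by $\partial(M^*)$.

Suppose $|S\cap X|$ is even. This set contains the free request of $S$, so it contains an odd number of released requests. Some released pair in $S$ therefore has exactly one member in $X$. Its path contains an edge from $S\cap X$ to $S\setminus X$, which is counted by $\partial(H)$.

In each case, $S$ is charged to a unit on the right of (6) that is identified by an endpoint in $S\cap X$. Different clusters are charged to different units, which proves (6).

**Second inequality:**
$$\sum_{e\in H}\ell_e\le2A+\partial(H).\tag{7}$$
Form a graph $G$ whose nodes are the clusters at time $t$. Its edges are the edges of the final forest $H$ whose endpoints both lie in $X$ and belong to different clusters. Clusters are disjoint subtrees of the final $F$, so $G$ is a forest. In a forest, the sum of $\deg-2$ over the non-isolated nodes is at most $0$. Hence
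$$\sum_{S\text{ active}}\deg_G(S)\le2A+\#\{\text{inactive leaves of }G\}.\tag{8}$$

Let $S$ be an inactive leaf, and let $e$ be its edge in $G$. The edge $e$ is not yet in $F$, so it lies on the path $P$ of a pair released after time $t$. Follow $P$ through $e$ into $S\cap X$.

The path cannot end in $S\cap X$. An endpoint of $P$ that has arrived is still free at time $t$, and would make $S$ active. So $P$ leaves $S\cap X$ by an edge $e'\neq e$. The other endpoint of $e'$ is not in $X$, since otherwise $e'$ would be a second edge of $G$ at $S$. Thus $e'$ is counted by $\partial(H)$, and its endpoint in $X$ belongs to $S$.

Write $\partial(H)=\partial_{\rm act}+\partial_{\rm inact}$, according to whether the endpoint in $X$ belongs to an active cluster. We have shown that $G$ has at most $\partial_{\rm inact}$ inactive leaves. By the definition of $\ell_e$,
$$\sum_{e\in H}\ell_e=\sum_{S\text{ active}}\deg_G(S)+\partial_{\rm act}.$$
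Together with (8), this proves (7).

Finally, integrate (6) and (7), using (3) and (5):
$$W_1\le14\,\mathrm{OPT}+2\delta(H),\qquad 12\,\delta(H)\le2W_1+2\delta(H).$$
The second inequality gives $\delta(H)\le W_1/5$. Hence $W_1\le\frac{70}{3}\mathrm{OPT}$ and $\delta(H)\le\frac{14}{3}\mathrm{OPT}$. ∎

## 4. Stage 2: pairs whose paths are young

A released request enters a *pool*, and we forget which request it was released with.

> **Commit rule.** Suppose that at time $t$, pooled requests $u\prec v$ lie in the same tree of $H_t$. Let $b$ be the earliest request on the path between them, endpoints included. If
> $$f_b(t)\le2f_u(t),$$
> remove $u,v$ from the pool and *commit* the pair $\pi=\{u,v\}$.

Denote this path by $P_\pi$. The *weight* of $\pi$ is $w(\pi)=f_b(t)$. By (1), the weight is the largest delay of any request on $P_\pi$ at the time of commitment. By (1) and (4),
$$d(e)\le w(\pi)/6\qquad\text{for every }e\in P_\pi.\tag{9}$$

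Requests enter and leave the pool in pairs within one tree, and trees never split. So **every tree of $H_t$ contains an even number of pooled requests**. For fixed $u,v$ in one tree, (1) gives $f_b(t)\le f_u(t)+\tau(b,u)$, so the commit condition holds for all large $t$. Hence every request is eventually committed.

The rule never refers to the length of a path. Two pooled requests in one tree wait only because the path between them dips far into the past. The next lemma bounds the total depth of such dips. Its proof is the "elder rule" accounting familiar from persistent homology.

For $e\in H$, let $b_e$ be its earlier endpoint. Fix an ordering of the edges of $H$ by $b_e$, latest first. Starting from isolated vertices, insert the edges in this order. When $e$ is inserted, it joins two components $C_e\ni b_e$ and $C_e'$. Let $q_e$ be the earlier of the two requests $\operatorname{last}(C_e)$ and $\operatorname{last}(C'_e)$, where "first" and "last" refer to $\prec$. Define
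$$p_e=\tau(b_e,q_e).$$
These quantities are used only in the analysis.

**Lemma 5.** $\sum_{e\in H}p_e\le\tau(H)$.

*Proof.* Put $\operatorname{span}(C)=\tau(\operatorname{first}(C),\operatorname{last}(C))$. By the choice of ordering, $b_e$ is the first request of $C_e\cup C_e'$. Therefore
$$
\begin{aligned}
p_e+\operatorname{span}(C_e\cup C'_e)
&=\tau(b_e,\operatorname{last}(C_e))+\tau(b_e,\operatorname{last}(C'_e))\\
&\le\operatorname{span}(C_e)+\tau(e)+\operatorname{span}(C'_e).
\end{aligned}
$$
Sum over $e$. The spans telescope, singletons have span $0$, and the final spans are nonnegative. ∎

Let $W_2$ be the sum, over all requests $r$, of $f_r$ at the time $r$ is committed.

**Lemma 6.** *$W_2\le54\,\mathrm{OPT}$ and $\sum_\pi w(\pi)\le108\,\mathrm{OPT}$.*

*Proof.* Fix $(t,\theta)$, and let $Q$ be the number of pooled requests in $X$. By (2), $\iint Q=W_2-W_1$.

Call $e\in H$ *critical* if $b_e\in X$ and $f_{b_e}(t)<2p_e$. Let $Z$ be the number of critical edges. By (2) and Lemma 5,
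$$\iint Z\le\sum_{e\in H}2p_e\le2\tau(H).\tag{10}$$
We claim that
$$Q\le2Z+\partial(H).\tag{11}$$

Let $K$ be a component of the subgraph of $H_t$ induced by $X$, and suppose it contains $j\ge1$ pooled requests. Insert only the edges of $K$, in the order fixed above. Exactly $j-1$ insertions join two parts that both contain a pooled request. We show that each such edge $e$ is critical.

Choose pooled requests $u\prec v$, one from each part. The path between them consists of $e$ and edges that precede $e$ in the ordering, so its earliest request is $b_e$. One of $u,v$ lies in $C_e$ and the other in $C'_e$, so $u\preceq q_e$. The pair $u,v$ does not satisfy the commit condition at time $t$. By (1),
$$f_{b_e}(t)>2f_u(t)\ge2f_{q_e}(t)\ge2\bigl(f_{b_e}(t)-p_e\bigr).$$
Hence $f_{b_e}(t)<2p_e$. Also $b_e\in K\subseteq X$, so $e$ is critical.

Thus $K$ contains at least $j-1$ critical edges. There are two cases.

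* If $K$ is a whole tree of $H_t$, then $j$ is even, so $j\le2(j-1)$.
* Otherwise an edge of $H_t$ leaves $K$. That edge is counted by $\partial(H)$, and $j\le2(j-1)+1$.

Summing over $K$ proves (11). Integrating it, and using (3), (10) and Lemma 4, gives
$$W_2\le W_1+6\tau(H)\le54\,\mathrm{OPT}.$$
By the commit rule, $w(\pi)$ is at most twice the delay of the earlier member of $\pi$ at commitment. So $\sum_\pi w(\pi)\le2W_2$. ∎

**Proof of Theorem 2.** Match every pair as soon as it is committed. In an ultrametric, the distance between the ends of a path is at most the length of its longest edge. By (9) and Lemma 6, the total cost is at most
$$W_2+\tfrac16\sum_\pi w(\pi)\le72\,\mathrm{OPT}.$$

In a 2-HST, edge weights at least halve from each level to the one below. The largest edge weight on the tree path between two leaves defines an ultrametric, and it is within a factor $4$ of their distance. So the same argument applies with the connection term multiplied by $4$. ∎

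## 5. Stage 3: batches

Let $N_t$ be the smaller of the size and the aspect ratio of the set of locations requested by time $t$. A single point has aspect ratio $1$. The value $N_t$ is nondecreasing in $t$ and at most $N$. For each integer $k\ge1$, put
$$\rho_k=2^k,\qquad L_k=2^{4^k}.$$

Suppose $\pi$ is committed at time $t$. If $w(\pi)=0$, match it at once. By (9), this costs nothing. Otherwise:

1. Let $k$ be the least positive integer with $N_t\le L_k$.
2. Let $\lambda=\lambda(\pi)$ be the least integer power of $\rho_k$ strictly greater than $w(\pi)$. Negative exponents are allowed.
3. Add $\pi$ to the open batch of *type* $(k,\lambda)$, opening one if there is none.

> **Closing rule.** A batch of type $(k,\lambda)$ closes as soon as some request on the path of one of its pairs has delay $2\lambda$. The algorithm then matches the members of the batch's pairs by a perfect matching of minimum total distance $d$.

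When a pair joins a batch, all requests on its path have delay less than $\lambda$. Delays are continuous and unbounded. So every batch closes, and each of its requests pays delay at most $2\lambda$.

**Lemma 7.** *For each type, an edge of $H$ lies on paths of at most two batches of that type.*

*Proof.* Number the batches of type $(k,\lambda)$ in time order. Suppose a request $r$ lies on a path of batch $i$ and on a path of batch $j\ge i+2$.

Let $s$ be a request whose delay closes batch $i+1$, at time $t_2$. Let $t_1$ be a time at which a pair whose path contains $s$ joined that batch. Then $f_s(t_1)<\lambda$ and $f_s(t_2)=2\lambda$. The request $r$ has arrived by time $t_1$.

If $r\preceq s$, then $f_r(t_2)\ge2\lambda$. If $r\succ s$, then (NC) gives
$$f_r(t_2)-f_r(t_1)\ge f_s(t_2)-f_s(t_1)>\lambda.$$
In both cases $f_r(t_2)>\lambda$. So $r$ cannot lie on the path of a pair that joins a batch of this type at time $t_2$ or later, a contradiction. ∎

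Call an edge *long* for type $(k,\lambda)$ if $d(e)>\lambda/L_k$.

**Lemma 8.** *Let $B$ be a batch of type $(k,\lambda)$ with $|B|$ pairs, and let $E_B$ be the union of the edge sets of their paths. The connection cost of $B$ is at most*
$$\lambda|B|+\sum_{e\in E_B,\ e\text{ long}}d(e).$$

*Proof.* Take the symmetric difference of the paths of $B$. Its odd-degree vertices are exactly the $2|B|$ members of the pairs of $B$. Repeatedly delete a path between two odd-degree vertices in the same component. This yields $|B|$ edge-disjoint paths in $E_B$ whose endpoints form a perfect matching of those requests. It suffices to show that each such path $P$, with endpoints $u,v$, satisfies
$$d(u,v)\le\lambda+\sum_{e\in P,\ e\text{ long}}d(e).\tag{12}$$

Let $Y$ be the set of locations requested by the time the last pair joined $B$. The path $P$ gives a walk in $Y$. By the choice of $k$, the size or the aspect ratio of $Y$ is at most $L_k$.

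Suppose $|Y|\le L_k$. Erase the loops of the walk. Fewer than $L_k$ steps remain, so the remaining steps that are not long have total length at most $\lambda$. This gives (12).

Suppose the aspect ratio is at most $L_k$. If $d(u,v)\le\lambda$, there is nothing to prove. Otherwise every nonzero distance in $Y$ exceeds $\lambda/L_k$. Every nonzero step is then long, and (12) follows from the triangle inequality. ∎

**Proof of Theorem 1.** Let $\kappa$ be the least positive integer with $N\le L_\kappa$. Only types with $k\le\kappa$ occur. Summing over pairs of positive weight, Lemma 6 gives
$$\sum_\pi\lambda(\pi)\le2^\kappa\sum_\pi w(\pi)\le108\cdot2^\kappa\,\mathrm{OPT}.$$
The total delay cost is at most $4\sum_\pi\lambda(\pi)$. The terms $\lambda|B|$ in Lemma 8 add up to $\sum_\pi\lambda(\pi)$.

It remains to count how often an edge $e\in H$ is charged as a long edge. If this happens in a batch of type $(k,\lambda)$, then (9) and the definition of long give
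$$d(e)\le\lambda<L_k\,d(e).$$
This range contains at most $\lceil4^k/k\rceil$ powers of $\rho_k$. By Lemma 7, the edge is charged at most twice for each of them. Since $\delta(H)\le5\,\mathrm{OPT}$, the total cost is at most
$$\Bigl(540\cdot2^\kappa+10\sum_{k=1}^{\kappa}\bigl\lceil 4^k/k\bigr\rceil\Bigr)\mathrm{OPT}=O\!\left(\frac{4^\kappa}{\kappa}\right)\mathrm{OPT}.$$
Either $\kappa=1$, or $4^{\kappa-1}<\log_2N\le4^\kappa$. The theorem follows. ∎

## 6. The lower bound for every concave delay

For linear delay, the following bound is due to Ashlagi et al. [2]. Our instance is a variant of the multi-phase line constructions of [2, 3].

**Proposition 9.** *Fix a concave delay function $D$ and an integer $k\ge1$, and let $q=2k$. On $q^k+1$ equally spaced points of $[0,1]$, every randomized algorithm has competitive ratio at least $k/16$. This holds even on inputs with at most $4q^k$ requests.*

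*Proof.* For $0\le i<k$, put $n_i=q^{k-i}$. Define times by $t_0=0$ and $D(t_{i+1})=1/n_i$. Phase $i$ is the interval $[t_i,t_{i+1})$.

For each $i$, divide $[0,1]$ into $n_i$ equal cells. Let $\xi_i$ be the function that equals an independent fair bit on each cell and is zero outside $[0,1]$. At time $t_i$, place one request at each discontinuity of $\xi_i$. The number of these requests is even and at most $n_i+1$. The total is therefore at most $4q^k$.

*The optimum.* Sort all requests by location and pair them consecutively. The connection cost is at most $1$. A pair whose later request arrives in phase $i$ has delay at most $D(t_i)$. So the total delay is at most
$$\sum_{i=1}^{k-1}(n_i+1)D(t_i)\le 2k/q=1.$$
Thus $\mathrm{OPT}\le2$ on every outcome.

*An online algorithm.* By Yao's principle, it suffices to show that every deterministic algorithm has expected cost at least $k/8$.

Let $g_i(x)$ be the parity of the number of requests to the left of $x$ that are pending throughout phase $i$, and let $g_{-1}=0$. The function $g_{i-1}$ is independent of $\xi_i$. Up to finitely many points, the segments between the pairs matched in phase $i$ cover the support of $g_{i-1}\oplus\xi_i\oplus g_i$.

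Group the cells of phase $i$ into $n_i/2$ disjoint open intervals of two cells each. For such an interval $J$ and a $\{0,1\}$-valued function $h$, let $\|h\|_J$ be the $L^1(J)$-distance from $h$ to the nearer of the constants $0$ and $1$.

Put $h=g_{i-1}\oplus\xi_i$. Flipping the bit of one cell of $J$ changes $h$ into a function $h'$ with
$$\|h\|_J+\|h'\|_J\ge\|h\oplus h'\|_J=1/n_i.$$
Hence $\|h\|_J\ge1/(2n_i)$ with probability at least $1/2$. In that event, one of the following holds.

* The function $g_i$ is constant on $J$. Then the segments matched in phase $i$ have total length at least $1/(2n_i)$ inside $J$.
* Some request located in $J$ is pending throughout phase $i$. By concavity, it pays at least $D(t_{i+1})-D(t_i)\ge1/(2n_i)$ during the phase.

These charges are disjoint over intervals and phases. Each phase therefore costs at least $\frac{n_i}{2}\cdot\frac12\cdot\frac1{2n_i}=\frac18$ in expectation. ∎

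In this construction, $n$, $m$ and $\Delta$ are all at most $4(2k)^k$. Given a bound $x$ on any one of them, we may take $k=\Theta(\log x/\log\log x)$. Together with Theorem 1, this proves Corollary 3.

## 7. What remains open

Our proof uses parity in all three stages, and it does not extend directly to the bipartite problem. For that problem with linear delay, the best upper bounds are $O(\log n)$ randomized [2, 3] and $O(\log m)$ deterministic [12]. The best lower bound is $\Omega(\sqrt{\log n/\log\log n})$ [2].

## References

1. S. Ahmadian, S. Chawla, R. Kumar, M. Purohit, S. Zhang. A general framework for matching with delays. arXiv:2610.21285, 2026.
2. I. Ashlagi, Y. Azar, M. Charikar, A. Chiplunkar, O. Geri, H. Kaplan, R. Makhijani, Y. Wang, R. Wattenhofer. Min-cost bipartite perfect matching with delays. APPROX/RANDOM 2017.
3. Y. Azar, A. Chiplunkar, H. Kaplan. Polylogarithmic bounds on the competitiveness of min-cost (bipartite) perfect matching with delays. SODA 2017; arXiv:1610.05155.
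4. Y. Azar, J. Gan, S. Lewkowicz, X. Sun, S. W. Umboh. Noncrossing is all you need: Beyond identical delay functions in online matching with delays on general metrics. arXiv:2611.05769, 2026.
5. Y. Azar, A. Jacob-Fanani. Deterministic min-cost matching with delays. arXiv:1806.03708, 2018.
6. Y. Azar, R. Ren, D. Vainstein. The min-cost matching with concave delays problem. SODA 2021; arXiv:2011.02017.
7. M. Bienkowski, A. Kraska, H.-H. Liu, P. Schmidt. A primal-dual online deterministic algorithm for matching with delays. WAOA 2018; arXiv:1804.08097.
8. L. Deryckere, S. W. Umboh. Online matching with set and concave delays. arXiv:2211.02394, 2022.
9. M. Dufay, R. Wattenhofer. A deterministic polylogarithmic competitive algorithm for matching with delays. SODA 2026; arXiv:2510.20588.
10. Y. Emek, S. Kutten, R. Wattenhofer. Online matching: Haste makes waste! STOC 2016; arXiv:1603.03024.
11. M. X. Goemans, D. P. Williamson. A general approximation technique for constrained forest problems. SIAM Journal on Computing 24(2), 1995.
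12. T.-W. Kuo. A deterministic $O(\log m)$-competitive algorithm for online minimum cost bipartite matching with delays. arXiv:2611.01553, 2026.
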